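\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\ric}{{\rm Ric}}
\newcommand{\pd}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{A non-recollapse result for closed universes\\ with collisionless matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the closed-universe recollapse conjecture is false for the Einstein--Vlasov system with zero cosmological constant. Every closed $3$-manifold, including $S^3$ and $S^1\times S^2$, carries smooth expanding initial data whose maximal globally hyperbolic development contains a future complete timelike geodesic and no maximal Cauchy surface. The main step is the construction of a solution with a cosmological observer horizon. The horizon is produced by an infinite sequence of collisions of gravitational waves, emitted by thin sheets of particles of rapidly decreasing mass.
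\end{abstract}

\tableofcontents

\section{Introduction}

A spherical Friedmann universe filled with dust or radiation stops expanding and collapses in finite time. It has long been expected that this is due to its topology and not to its symmetry. The expectation was formulated by Barrow, Galloway and Tipler \cite{BGT} as the closed-universe recollapse conjecture. Its strong form predicts a maximal Cauchy surface followed by a final singularity. The following weak form is due to Burnett \cite{Bur93}. The non-negative pressures condition requires the Einstein tensor to be non-negative on spacelike vectors.

\begin{conj}\label{conj}
Let $(M,g)$ be a spacetime with Cauchy surfaces diffeomorphic to $S^3$ or $S^1\times S^2$. If the dominant energy and non-negative pressures conditions hold, then the lengths of the timelike curves in $M$ are bounded above.
\end{conj}

Recollapse was proved for Bianchi IX spacetimes by Lin and Wald \cite{LW}. The ever-expanding models in \cite{BGT,CH} have negative pressures. In spherical symmetry the conjecture is a theorem.

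\begin{thm}[\cite{Bur95}]
In a spherically symmetric spacetime with compact Cauchy surfaces which satisfies the dominant energy and non-negative pressures conditions, the lengths of timelike curves are bounded above.
\end{thm}

Energy conditions are only inequalities, and the question of physical interest concerns matter which obeys its own equations of motion. The standard test case is collisionless (Vlasov) matter. It satisfies both conditions of Conjecture \ref{conj}, as well as the strong energy condition, and it forms no singularities on a smooth background. Burnett and Rendall \cite{BR} proved the strong form of the conjecture for spherically symmetric Einstein--Vlasov spacetimes with a constant mean curvature $S^1\times S^2$ Cauchy surface.

Our main result is that even the weak form fails for this matter model. Particles have unit mass, and there is no cosmological constant. We call initial data \emph{admissible} if they are smooth, satisfy the constraints, and the distribution function and all its derivatives decay faster than every power of the momentum.

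\begin{thm}\label{thm: main}
Every closed connected $3$-manifold carries admissible Einstein--Vlasov data with mean curvature $H>0$ whose maximal globally hyperbolic development contains a future complete timelike geodesic. This development has no smooth spacelike Cauchy surface with $H\le0$.
\end{thm}

The reason is that the topology can be hidden behind an observer horizon. Such horizons play a central role in the work of Galloway and Ling on constant mean curvature Cauchy surfaces. In a future timelike complete spacetime with compact Cauchy surfaces they are excluded by nonpositive timelike sectional curvature \cite{GL18}, but not by the strong energy condition \cite[Section 5.1]{GL}. The example in \cite{GL} is a prescribed warped product with negative pressures. We show that collisionless matter can create a horizon by its own evolution.

\begin{thm}\label{thm: horizon}
There are admissible Einstein--Vlasov data on $(\mathbb R/6\mathbb Z)\times T^2$ whose maximal globally hyperbolic development contains a future complete timelike geodesic lying in the domain of dependence of $(-1,1)\times T^2$.
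\end{thm}

The mechanism is as follows. Let $(y,z)$ be coordinates on $T^2$. A thin sheet of particles streaming in the $\pm y$ directions, however light, eventually makes the $y$-circles grow, and this growth spreads as a plane wave. A second sheet does the same for the $z$-circles. To increase the area of the tori by a factor $e^L$, the sheets need about $L$ e-foldings of proper time. Where the two waves collide, however, proper time increases by about $L^3$ e-foldings. This is long enough for a much lighter pair of sheets to repeat the process inside a small part of the collision region.

For background on colliding plane waves see \cite{Grif}. Constructions with infinitely many layers, each amplified by the preceding one, are known in fluid dynamics; see e.g.\ \cite{CMZ}. We place the sheets by a shooting argument of Wa\.zewski type.

Section \ref{sec: prelim} collects the equations. Theorem \ref{thm: horizon} is proved in Section \ref{sec: horizon}, and Theorem \ref{thm: main} is deduced from it in Section \ref{sec: top}. Section \ref{sec: comments} describes what remains open.

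\section{Spacetime and Einstein--Vlasov preliminaries}\label{sec: prelim}

A solution of the Einstein--Vlasov system is a spacetime $(M,g)$ with a function $f\ge0$ on the future unit mass shell, constant along the geodesic flow, such that the Einstein tensor equals $T_{ab}=\int fp_ap_b$. Admissible data on a closed manifold have a maximal globally hyperbolic development, and local uniqueness and Cauchy stability hold \cite{CB,Ring}.

We consider data on $T^3$, with coordinates $(x,y,z)$, which are invariant under translations and reflections of $y$ and of $z$. We also require invariance under the \emph{mirror map} $(x,y,z)\mapsto(-x,z,y)$. The development inherits these symmetries, and
\[
g=e^{-2\beta}\big(-e^{2\omega}dU\,dV+R^2dy^2\big)+e^{2\beta}dz^2 ,
\]
where $R,\beta,\omega$ depend on $(U,V)$. The initial surface is $U+V=0$, on which $x=V=-U$. We only consider its future. Put $r=\log R$. The mirror symmetry gives $r(V,U)=r(U,V)$ and $\beta(V,U)=(r-\beta)(U,V)$. A \emph{ray} is a line on which $U$ or $V$ is constant, and the \emph{center} is the line $U=V$.

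We use the following theorem of Andr\'easson, Rendall and Weaver \cite{ARW}. For smooth non-flat $T^2$-symmetric data on $T^3$ with $f$ compactly supported, the maximal development is foliated by the compact level sets of $R$, whose range is an interval $(R_0,\infty)$. Thus such a solution continues in the $(U,V)$ plane as long as $R$ stays bounded.

Let $D=T_{UV}$, and let $D_y,D_z$ be the pressures in the $y$ and $z$ directions multiplied by $\frac14e^{2\omega-2\beta}$. Then $D_y,D_z\ge0$ and $D_y+D_z\le D$. Put $E=D-D_y+D_z\in[0,2D]$. The Einstein equations are
\begin{align}
R_{UV}&=RD,\label{eq: R}\\
2\beta_{UV}+r_U\beta_V+r_V\beta_U&=E,\label{eq: beta}\\
\omega_{UV}&=-\beta_U\beta_V-D_y,\label{eq: omega}\\
\pd_U(e^{-2\omega}R_U)&=-e^{-2\omega}R\,(2\beta_U^2+T_{UU}),\label{eq: ray}
\end{align}
together with \eqref{eq: ray} for $V$. Our data will have $R_U,R_V>0$, and this persists by \eqref{eq: R}. Define
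\[
F=-2\beta_U/r_U,\qquad G=2\beta_V/r_V .
\]
The equations give
\begin{gather}
F_V=\tfrac12r_V(F+G)-\frac{FD+E}{r_U},\qquad
G_U=\tfrac12r_U(F+G)-\frac{GD-E}{r_V},\label{eq: FG}\\
\pd_V\big(\omega_U-\tfrac14F^2r_U\big)=\tfrac14F^2D+\tfrac12FE-D_y .\label{eq: Gamma}
\end{gather}
Equation \eqref{eq: Gamma} also holds with $(U,V,F)$ replaced by $(V,U,-G)$.

For a particle with momentum $p$, put $p_U=-g(p,\pd_U)>0$ and $p_V=-g(p,\pd_V)>0$. The covariant components $p_y,p_z$ are conserved, and $p_x=p_U-p_V$. If $p_y\ne0$, set
\[
q_U=\frac{2p_U}{|p_y|},\quad q_V=\frac{2p_V}{|p_y|},\quad \psi=\omega-r,\quad
\e=\frac{R^2e^{-2\beta}(1+p_z^2e^{-2\beta})}{p_y^2}.
\]
The mass shell relation and the geodesic equation read
\begin{equation}\label{eq: geo}
q_Uq_V=e^{2\psi}(1+\e),\qquad \frac{dV}{dU}=\frac{q_U}{q_V},\qquad
\frac{d\log q_U}{dU}=\pd_U\big(2\psi+\log(1+\e)\big),
\end{equation}
and likewise for $q_V$.

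We give the set of particles the measure $d\mu=\frac12|p_y|f\,dx\,dp_x\,dp_y\,dp_z$, computed on the initial surface. Send each particle to the point where it crosses a given line. By the definition of $T_{ab}$, we have the following \emph{flux identities}, and those obtained by exchanging $U$ and $V$.
\begin{itemize}
\item On a ray $U=\text{const}$, the images of $q_U\,d\mu$ and $q_V\,d\mu$ are $RD\,dV$ and $RT_{VV}\,dV$.
\item On a line $U+V=\text{const}$, the image of $q_U\,d\mu$ is $R(D+T_{UU})\,dU$.
\end{itemize}
The \emph{strength} of a family of particles in a region is
\[
\int\sup\Big(\frac{q_U}{R_U}+\frac{q_V}{R_V}\Big)d\mu ,
\]
the supremum being taken over the part of each world line in the region. It bounds the contribution of the family to the integrals $\int D\,dV/r_U$, $\int D\,dU/r_V$, $\int T_{UU}\,dU/r_U$ and $\int T_{VV}\,dV/r_V$ along rays.

Equations \eqref{eq: R}--\eqref{eq: geo} and the flux identities keep their form when $U$ and $V$ are reparametrized. They also do so when constants are added to $r,\beta,\omega$, if $q_U,q_V$ and $d\mu$ are multiplied by suitable constants and $\e$ keeps its value. These changes do not affect $F$, $G$ or the strength. Whenever we divide $R$ by a constant, we divide $e^\omega$ and $d\mu$ by the same constant, so that $\psi$ is unchanged.

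\section{Proof of Theorem \ref{thm: horizon}}\label{sec: horizon}

\subsection{The initial data}

The construction depends on large numbers $L_0$ and $K_1\le K_2\le\cdots$. Put
\[
L_n=K_nL_{n-1},\qquad P_n=L_n^3/K_n=K_n^2L_{n-1}^3,\qquad P_0=L_0^3 .
\]
When $n$ is fixed we write $\ell=L_{n-1}$, $L=L_n$, $K=K_n$, $P=P_n$. Positive constants $c,C$, and those implicit in $\asymp$ and $O(\cdot)$, do not depend on $n,K,\ell$. Constants $C_K$, and those implicit in $\lesssim$ and $\gtrsim$, may depend on $K$.

All statements are made for $K\ge K_*$ and $\ell\ge\ell_*(K)$, with $K_*$ and $\ell_*(K)$ sufficiently large. We take $K_1=K_*$ and $L_0\ge\ell_*(K_*)$, and let $K_n\to\infty$ so slowly that $L_{n-1}\ge\ell_*(K_n)$ for all $n$.

On the initial surface, with $x\in\mathbb R/6\mathbb Z$, prescribe
\[
R=R_U=R_V=1,\qquad \beta_U+\beta_V=1 .
\]
Let $\beta$ be odd, with $|\beta_x|\le L_0$, and with $\beta=L_0x$ for $|x|\le1$. The constraints are
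\[
2\omega_U=2\beta_U^2+D+T_{UU},\qquad 2\omega_V=2\beta_V^2+D+T_{VV}.
\]
Their difference is $(\omega-\beta)_x=-\frac12\int fp_x\,dp_x\,dp_y\,dp_z$. The right side is odd in $x$, so there is a periodic solution $\omega$ with $\omega(0)=0$. The sum of the constraints then determines $\omega_U+\omega_V$. Thus any $f$ with the required symmetries determines data. Changing $f$ in $|x|>b$ does not change the data in $|x|\le b$, and hence does not change the solution in $\{U,V\le b\}$.

Fix a nonzero even $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$. The function $f$ will be the sum of \emph{sheets} $f_n$ and their mirror images, where
\begin{align*}
f_1&=c_1\,\chi\big(L_0^2(x+x_1)\big)\,\chi(p_x)\,\chi\big(|p_y|-e^{P_0}\big)\,\chi(p_z),\\
f_{n+1}&=e^{-L_n^3}\,\chi\big(e^{P_n}(x+x_{n+1})\big)\,\chi\big(p_x-e^{2P_n}\big)\,\chi\big(|p_y|-e^{P_n}\big)\,\chi(p_z),\quad n\ge1 .
\end{align*}
The positions $x_n\in(0,1)$ and the constant $c_1$ are chosen below. The total $d\mu$-measure of the sheet under discussion is denoted by $\mu$. For sheet $n+1$ we have $\mu\asymp e^{-L_n^3}$. Until the end of the proof only finitely many sheets are present, each with its mirror image.

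The choice of $c_1$ will give $D+T_{UU}\le1$ initially. The matter terms in \eqref{eq: FG} do not increase $|F|$ when $|F|\ge2$, and likewise for $G$. Therefore \eqref{eq: FG} and \eqref{eq: Gamma} give
\begin{equation}\label{eq: crude}
|F|,|G|\le2L_0R,\qquad r_U+|\beta_U|+|\omega_U|\le CL_0^2RR_U .
\end{equation}

The following lemma says that a sheet travels along a ray, and has almost no effect, until $\omega$ has become very large.

\begin{lem}\label{lem: fast}
Suppose that $r,|\beta|,|\omega|,\log R_U\le P/100$ on a past set contained in $\{U,V\le1\}$. In this set, every particle of sheet $n+1$ has
\[
U=x_{n+1}+O(e^{-P}),\qquad \log q_U=P+\log2+O(e^{-P}),\qquad \e\le e^{-P},
\]
and the strength of the sheet is at most $e^{-L^3/2}$.
\end{lem}

\proof
The bound on $\e$ is immediate, and the other two relations hold initially. While $q_U\ge e^P$, \eqref{eq: geo} gives $dU/dV\le e^{-3P/2}$, and \eqref{eq: crude} gives $|d\log q_U/dU|\le e^{P/10}$. As $V$ increases by at most $2$, the relations persist. The last claim follows from $R_U,R_V\ge1$ and $q_V\le q_U$.
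\qed

\medskip

We now describe the state from which a sheet starts to act. The definition involves constants $C_0,N_1,N_2,C_1$. The constant $C_0$ and a further constant $N$ are numerical, and are fixed in the proof of Proposition \ref{prop: capture}. After them we choose $N_1$, $N_2$, $C_1$, $K_*$ and $\ell_*(K)$, in this order.

Given $\rho_n\ge1$, divide $R$ by $\rho_n$, and choose mirror symmetric null coordinates in which the level set $\{R=1\}$ is the line $U+V=0$, with $R_U=R_V=\ell^{-2}$ along it. This is possible since $R_UdU+R_VdV=0$ on a level set. We say that sheet $n$ is \emph{ready} if, for some $\rho_n$, the following hold in this normalization.
\begin{itemize}
\item[(R1)] There is $U_c\in[N_2L,2N_2L]$ such that every particle of sheet $n$ crosses the level set in $|U-U_c|\le1$. At the crossing, $\ell^6\mu q_U$ and $\ell^6\mu q_V$ lie in $[C_0^{-1},C_0]$.
\item[(R2)] On the segment $S_n=\{U+V=0,\ |U|\le U_c+N_1L\}$, both $F/\ell$ and $G/\ell$ lie in $[C_0^{-1},C_0]$. No earlier sheet meets $S_n$.
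\item[(R3)] In the original normalization, $J^-(S_n)\subset\{U,V<1\}$, and on this set
\[
r,\ |\beta|,\ \log R_U,\ \log R_V\le C_1\ell,\qquad |\omega|\le C_1\ell^3 .
\]
\end{itemize}
Let $b_n$ be the original coordinate of the ray $U=U_c+1$. We say that sheet $n$ is \emph{stably ready} if it is ready, with the same $\rho_n$ and $U_c$, whenever the later sheets present are supported initially in $b_n<|x|<1$.

Take $\rho_1=1$ and $x_1=N_2L_1/L_0^2$, and choose $c_1$ so that $\mu e^{\beta(-x_1)}=L_0^{-4}$. Then sheet $1$ is stably ready.

In the next two subsections we assume that sheet $n$ is ready, and use the normalization above.

\subsection{The wave emitted by a sheet}

\begin{prop}\label{prop: wave}
The solution exists on the triangle
\[
\cT=\{U+V\ge0,\ V\le0,\ U\le U_c+N_1L\},
\]
and $r,\beta,\omega,\log R_U,\log R_V$ vary by $O(L)$ on it. Sheet $n$ does not meet the side $V=0$. Along this side $r$ increases from $0$ to more than $NL$, and
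\begin{equation}\label{eq: output}
-e^{-L}\le F\lesssim\ell,\qquad \int F_+\,dr\lesssim1,\qquad F\lesssim1\ \text{ where }R\ge C_K .
\end{equation}
\end{prop}

\proof
Translate the coordinates so that $(U_c,-U_c)$ becomes the origin. Then $\cT$ is bounded by the \emph{base} $U+V=0$, the \emph{top} $V=U_c$, and the ray $U=N_1L$. Add constants to $\beta$ and $\omega$ so that they vanish at the origin. Define
\[
I=\iint r_Ur_V,\qquad J=-\iint\beta_U\beta_V ,
\]
the integrals being over the past in $\cT$ of the point considered.

We argue by continuity in $\bar U$. Assume that on $\cT\cap\{U\le\bar U\}$ the sheet does not meet the top, and that
\begin{equation}\label{eq: boot}
J\le C_*K^2,\qquad \log R_U,\ \log R_V,\ |\beta|,\ |\omega|\le L^2,
\end{equation}
where $C_*$ is fixed in Step 4. We will improve these assumptions. Call a quantity \emph{negligible} if its size is at most $\exp(-\ell^3/K+CL^2)$. By (R3) and Lemma \ref{lem: fast}, the later sheets have negligible strength. The earlier sheets and the mirror image of sheet $n$ do not meet $\cT$. Sheet $n$ has negligible $\e$, and it contributes at most $2(\sup\e)D$ to $E$. Hence the integrals of $E/r_U$ along $U=\text{const}$, and of $E/r_V$ along $V=\text{const}$, are negligible.

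\step{Step 1: monotonicity.} On the base $F,G>0$. By \eqref{eq: FG}, their negative parts are bounded by a negligible multiple of $R$. So, up to negligible errors,
\[
\beta_U\le0\le\beta_V,\qquad J,\ J_U,\ J_V\ge0 .
\]
On the base $|\beta_U|,|\beta_V|\le C/\ell$. It follows that $|\beta|$, and the total variation of $\beta$ along any ray, are at most $CK$.

By \eqref{eq: R} and \eqref{eq: omega}, up to an error which is negligible together with its first derivatives,
\begin{equation}\label{eq: rep}
\omega+r=\tfrac12\log A(U)+\tfrac12\log B(V)+J-I .
\end{equation}
Here $A(0)=B(0)=1$, and $A,B$ are determined by the data on the base. There $R_{UU}=R_{UV}$, so \eqref{eq: ray} gives
\[
(\log A)'=\ell^{-2}\big(\tfrac12F^2+2\big)+\ell^2(D+T_{UU}).
\]
The first term is $\asymp1$. The second is non-negative, with integral $O(\ell^{-4})$. The same holds for $B$. In particular (R1) now says that $q_U,q_V\asymp1$ on the base, and that $\mu\asymp\ell^{-6}$.

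Since $\psi=(\omega+r)-2r$, and $I$ and $r$ increase in both variables, \eqref{eq: geo}, \eqref{eq: boot} and \eqref{eq: rep} give
\begin{equation}\label{eq: q}
q_U\lesssim A,\qquad q_V\lesssim B
\end{equation}
for every particle of the sheet. Consequently $R_U\lesssim\ell^{-2}+\mu A$ and $R_V\lesssim\ell^{-2}+\mu B$.

\step{Step 2: growth of the area.} Define $U_1,V_1\asymp\log\ell$ by $\mu A(U_1)=\mu B(V_1)=1$. If $U\le U_1$ or $V\le V_1$, then $R\lesssim1$ and $I\le Rr\lesssim1$, so $e^{2\omega}\gtrsim AB$. By \eqref{eq: ray}, $e^{-2\omega}R_U$ is non-increasing in $U$. Comparing with its value at $U_1$, we find
\begin{equation}\label{eq: upper}
R^2R_U\lesssim\mu Ae^{-2I}\qquad(U\ge U_1,\ V\ge-2).
\end{equation}
Thus $R^3\lesssim1+\mu A$ for $V\ge-2$. In the same way $R^3\lesssim1+\mu B$ for $U\ge-2$.

Consider a ray $U=\text{const}\ge U_1$. Evaluating at the crossing points, we claim that
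\[
\int e^{-2\omega}q_V\,d\mu\lesssim\mu/A .
\]
For the particles which cross at $V\le V_1$ this follows from \eqref{eq: q}. By \eqref{eq: ray} for $V$ and the flux identity, the others contribute at most $(e^{-2\omega}R_V)(U,V_1)\lesssim\mu/A$. This proves the claim.

Now $e^{-2\omega}q_V\ge R^{-2}/q_U$ by \eqref{eq: geo}. If the whole sheet crosses the ray before the point $(U,V)$, the Cauchy--Schwarz inequality gives
\[
\mu^2\le\int q_U\,d\mu\int q_U^{-1}d\mu\lesssim R_U\cdot R^2\mu/A ,
\]
with $R$ and $R_U$ evaluated at $(U,V)$. The same applies at $(U',V)$ for $U_1\le U'\le U$. Hence at such a point
\begin{equation}\label{eq: lower}
R^2R_U\gtrsim\mu A,\qquad R^3\gtrsim\mu A .
\end{equation}
The corresponding statement with $U$ and $V$ exchanged has the same proof.

On the top, \eqref{eq: upper} and \eqref{eq: lower} show that $I\lesssim1$. By monotonicity of $I$ this holds everywhere, and so
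\begin{equation}\label{eq: conf}
ABR^{-2}\lesssim e^{2\omega}\lesssim ABR^{-2}.
\end{equation}

\step{Step 3: confinement.} By \eqref{eq: geo}, \eqref{eq: q} and \eqref{eq: conf}, each particle of the sheet satisfies $B\,dV/dU\lesssim AR^4\lesssim A^{7/3}$. Integration gives $B\lesssim A^{7/3}$, and similarly $A\lesssim B^{7/3}$. The sheet therefore lies in a wedge
\begin{equation}\label{eq: wedge}
V<C'U+C_K,\qquad U<C'V+C_K,
\end{equation}
where $C'$ depends only on $C_0$. With $N_2=2C'N_1$, the sheet stays away from the top.

\step{Step 4: the bound on $J$.} We first show that $\beta$ is small on the sheet. On a ray $V=\text{const}$, before it reaches the line $V=C'U+C_K$, we have $R_V\le2\ell^{-2}$. Equation \eqref{eq: beta} can be written as
\[
\pd_U(\sqrt R\,\beta_V)=\tfrac12\sqrt R\,(E-r_V\beta_U).
\]
With Step 1, it gives $\sqrt R\,\beta_V\le C/\ell$ on that line. By \eqref{eq: lower}, $\int R^{-1/2}dV\lesssim\log\ell$ along the line. Since $\beta_U\le0$ up to a negligible error, we get $\beta\lesssim\ell^{-1}\log\ell$ on the line, and then on the sheet. The other side of the wedge gives the same bound for $-\beta$.

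Put $w=\beta^2/2$. By \eqref{eq: beta},
\[
-\beta_U\beta_V=-w_{UV}-\tfrac12(r_Uw)_V-\tfrac12(r_Vw)_U+r_{UV}w+\tfrac12\beta E .
\]
Integrate over the past of a point. The terms at the vertex and on the two null sides are nonpositive, and the terms on the base are $O(K^2)$. As $r_{UV}=D-r_Ur_V$, we obtain
\[
J\le CK^2+\iint Dw,\qquad \iint D\le r+I\lesssim L ,
\]
with $C$ independent of $C_*$. Since $w\lesssim\ell^{-2}\log^2\ell$ on the sheet, $J\le CK^2+1$. This improves the first bound in \eqref{eq: boot} if $C_*=2C+2$. The other quantities in \eqref{eq: boot} have been shown to be $O(L)$. So the estimates hold on all of $\cT$.

\step{Step 5: the top.} By \eqref{eq: lower}, $r>NL$ at the end of the top if $N_1$ is large. The lower bound and the integral bound in \eqref{eq: output} come from Step 1. Integrating $\pd_V(\sqrt R\,r_UF)=\sqrt R\,(r_U\beta_V-E)$ along a ray $U=\text{const}$ gives, at the top,
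\begin{equation}\label{eq: Ftop}
r_UF\lesssim\ell^{-1}+\max r_U ,
\end{equation}
the maximum being over the ray.

If $U\le U_1$, then $R\lesssim1$, and $R_U\ge\ell^{-2}$ increases along the ray. So \eqref{eq: Ftop} gives $F\lesssim\ell$.

If $U\ge U_1$, then $r_U\gtrsim1$ at the top, by Step 2. We claim that $r_U\lesssim1$ on the whole ray. For $V\le-2$ we have $R_U\le2\ell^{-2}$. For $V\ge-2$, \eqref{eq: ray} and \eqref{eq: conf} give $R_U(U',V)\gtrsim R_U(U,V)$ when $U-1\le U'\le U$, whence $R\gtrsim R_U$. So \eqref{eq: Ftop} gives $F\lesssim1$.
\qed

\subsection{The collision of two waves}

We return to the coordinates of (R1). For $\rho\le e^{NL}$ let
\[
\cQ_\rho=\{U\ge0,\ V\ge0,\ R\le\rho\}.
\]
By Proposition \ref{prop: wave} and its mirror image, only sheets later than $n$ meet $\cQ_\rho$. Define new null coordinates $u=u(U)$ and $v=u(V)$ by
\[
u(0)=\tfrac12,\qquad u'=R_U\exp\int_0^U\frac{T_{UU}}{r_U}\,dU\quad\text{on }V=0 .
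\]
Put
\[
s=\log u,\quad t=\log v,\quad m=1+\min(s,t),\quad \tau=\sqrt{v/u},\quad \phi(u)=F_+(u,\tfrac12).
\]
In the rest of this section $\psi$ refers to the null coordinates $(s,t)$, and $\cA=2\psi_s$, $\cB=2\psi_t$. By (R3) and Proposition \ref{prop: wave}, the logarithm of the derivative of $s$ with respect to the original coordinate is $O(L)$. In particular $\psi=O(\ell^3)$ on $v=\frac12$.

\begin{prop}\label{prop: collision}
Suppose the matter in $\cQ_\rho$ has strength at most $L^{-3}$. Then on $\cQ_\rho$ we have $R_u,R_v=1+O(L^{-3})$ and, with numerical constants $c$ and $C$,
\begin{gather}
c\,(1+m\tau)\le F+1\le C\Big(1+(m+C_K)\tau+\phi(u)\sqrt{1+\tau^2}\Big),\label{eq: Fbound}\\
\frac{c\,m^2v}{u+v}-3\le\cA\le C\Big(\frac{(m+C_K)^2v}{u+v}+1+\phi(u)^2\Big).\label{eq: Abound}
\end{gather}
The same bounds hold for $G-1$ and $\cB$, with $u$ and $v$ exchanged. Moreover,
\begin{equation}\label{eq: mixed}
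|\psi_{st}|\le C_KL^2+2T_{st}.
\end{equation}
\end{prop}

\proof
The claim about $R_u,R_v$ follows from \eqref{eq: R} and the definition of $u$. Put $X=F+1$. By mirror symmetry $G(u,v)-1=X(v,u)$, so \eqref{eq: FG} reads
\[
X_v=\tfrac12r_v\big(X(u,v)+X(v,u)\big)+O(1+|X|)\,\pd_v\log R_u .
\]
As long as $X\ge\frac12$ in the past of a point, this gives
\begin{equation}\label{eq: volterra}
X=\big(1+O(L^{-3})\big)(X_0+\cV X),\qquad
\cV X=\int_{1/2}^v\frac{X(u,v')+X(v',u)}{2(u+v')}\,dv' .
\end{equation}
Here the subscript $0$ denotes the value at $(u,\frac12)$. Since $1-e^{-L}\le X_0\le1+\phi$, the inequality $X\ge\frac12$ persists. The Volterra operator $\cV$ is positive, so we may compare $X$ with sub- and supersolutions.

Direct differentiation shows that both $\tau$ and
\[
Y^-=\frac\pi2-2\arctan\tau+\tau\Big(4+\log\frac{uv}{u+v}\Big)
\]
solve $2(u+v)Y_v=Y(u,v)+Y(v,u)$. Also $Y^-\ge1$, $Y^-\asymp1+m\tau$ and $Y^-_0\asymp1$. Let $\Phi(u)=\int_{1/2}^u\phi(u')\,du'/u'$, which is $\lesssim1$ by \eqref{eq: output}. Then
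\[
Y^+=Y^-+\phi(u)\sqrt{1+\tau^2}+\tau\big(\Phi(u)+\Phi(v)\big)
\]
satisfies $2(u+v)Y^+_v\ge Y^+(u,v)+Y^+(v,u)$ and $Y_0^+\ge X_0$.

To absorb the error in \eqref{eq: volterra}, put $\delta=L^{-3/2}$, $Z^\pm=(u+v)^{\pm\delta}Y^\pm\asymp Y^\pm$, and
\[
W^\pm=Z_0^\pm+\delta\int_{1/2}^v\frac{Z^\pm(u,v')}{u+v'}\,dv' .
\]
Then $W^\pm\ge L^{-2}Z^\pm$. Indeed, for $v\le2u$ the first term suffices, and for $v\ge2u$ the integral over $[v/2,v]$ does. Therefore
\begin{align*}
Z^+-\cV Z^+&\ge W^+\ge\tfrac12Z_0^++\tfrac12L^{-2}Z^+,\\
Z^--\cV Z^-&=2Z_0^--W^-\le2Z_0^--L^{-2}Z^- .
\end{align*}
So $4Z^+$ is a strict supersolution of \eqref{eq: volterra}, and a small numerical multiple of $Z^-$ is a strict subsolution. This proves \eqref{eq: Fbound}. It follows that $(1+F^2)ur_u$ is bounded by the right side of \eqref{eq: Abound}, and hence by $C_KL^2$.

By \eqref{eq: ray} and the choice of $u$, the function $\Gamma=\omega_u-\frac14F^2r_u$, formed in the coordinates $(u,v)$, vanishes on $v=\frac12$. By \eqref{eq: Gamma}, $|u\Gamma|\le C_KL^2\cdot L^{-3}$. Now \eqref{eq: Abound} follows from
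\[
\cA=1+\big(\tfrac12F^2-2\big)ur_u+2u\Gamma,\qquad F^2\ge\tfrac12X^2-1 .
\]
The proof for $\cB$ is the same. Finally, \eqref{eq: mixed} follows from the identity $\psi_{UV}=(1+\frac14FG)r_Ur_V-D-D_y$, valid in any null coordinates.
\qed

\medskip

We record three consequences, using \eqref{eq: output}. First, $\beta$ varies by $O(L)$ on $\cQ_\rho$, because $\int\tau\,du/(u+v)\le\pi$. Second, along a causal curve in $\cQ_\rho\cap\{r\le\lambda\}$,
\begin{equation}\label{eq: var}
\int|\cA|\,ds+|\cB|\,dt\le C\lambda^3+C_KL^2 .
\end{equation}
Third, put $\xi=s-t$. There is a numerical constant $\xi_0\ge1$ such that, where $m\ge\sqrt L$,
\begin{equation}\label{eq: strip}
\begin{cases}
\cA\asymp\cB\asymp t^2 &\text{if }|\xi|\le\xi_0+1,\\
\cB\asymp t^2\text{ and }\cA\le\cB/2 &\text{if }\xi\ge\xi_0,\\
\cB\le\cA/2 &\text{if }\xi\le-\xi_0 .
\end{cases}
\end{equation}

\subsection{Placing the next sheet}

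By \eqref{eq: strip}, a fast particle entering the collision region is strongly decelerated and then pushed away from the center. We choose $x_{n+1}$ so that the next sheet stays near the center until it is ready.

\begin{prop}\label{prop: capture}
If sheet $n$ is stably ready, then $x_{n+1}$ can be chosen so that sheet $n+1$ is supported initially in $b_n<|x|<1$ and is stably ready, with $b_{n+1}>b_n$. The part of the center between $S_n$ and $S_{n+1}$ has length at least $1$.
\end{prop}

\proof
In Steps 1--4, sheet $n+1$ is the last one present. Let $t_1=C_2P^{1/3}=C_2K^{-1/3}L$, where $C_2\ge1$ is a numerical constant fixed in Step 2. Let $x_{n+1}$ range between the original coordinates of the rays $s=\ell$ and $s=2t_1$ of the solution without sheet $n+1$. These rays lie beyond $U=U_c+2$, up to which $R\lesssim1$ on $V=0$. So the new sheet is supported in $b_n<|x|<1$.

\step{Step 1: entry.} Call the particle with $x=-x_{n+1}$ and $(p_x,p_y,p_z)=(e^{2P},e^P,0)$ the \emph{reference particle}. Parametrize world lines by $t$, and put
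\[
Q=\log q_t,\qquad \zeta=\log\frac{ds}{dt}=\log\frac{q_t}{q_s}.
\]
For any other particle of the sheet, let $\Delta s$ and $\Delta Q$ be the differences from the reference particle at equal $t$, and let $\cN=|\Delta Q|+L|\Delta s|$.

Lemma \ref{lem: fast} applies until the sheet reaches $v=\frac12$. Together with \eqref{eq: geo} and \eqref{eq: crude}, it shows that on this ray
\[
\log q_s=P+O(L),\qquad \zeta=-2P+O(\ell^3),\qquad \cN\le e^{-P/2}.
\]
The solution is unchanged on the rays ahead of the new sheet. So, at the two ends of the parameter interval, the sheet enters with $|s-\ell|\le1$ and $|s-2t_1|\le1$ respectively.

Let $\rho^*\le e^{NL}$ be the largest level for which Proposition \ref{prop: collision} applies. In $\cQ_{\rho^*}$, \eqref{eq: geo} gives, up to errors $O(e^{-P})$ in the coefficients $\cA,\cB$,
\begin{equation}\label{eq: ode}
d\log q_s=\cA\,ds,\qquad Q'=\cB,\qquad \zeta'=\cB-\cA e^\zeta,\qquad \xi'=e^\zeta-1 .
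\end{equation}
By \eqref{eq: var}, all particles of the sheet have $q_s,q_t\le e^{CP}$ while $r\le4t_1$. For $K$ large the strength in that region is therefore at most $e^{-L^3/2}$, and $\rho^*>e^{4t_1}$.

\step{Step 2: the reference particle.} Put $\sigma=\mu q_t/v$ along it. We \emph{stop} it at the first time when
\[
\text{(a) }\ \xi=-\xi_0,\qquad\text{or (b) }\ \xi\ge\xi_0\text{ and }\zeta\ge0,\qquad\text{or (c) }\ \sigma=L^{-4}.
\]
Up to $t=\sqrt L$ we have $\xi>\xi_0$ and $-3P\le\zeta\le-P$. For later times before the stop, \eqref{eq: strip} gives a numerical constant $\zeta_0$ with two properties. If $\xi\ge\xi_0$ or $\zeta\le-\zeta_0$, then $\zeta'\ge ct^2$. If $|\xi|\le\xi_0$ and $\zeta\ge\zeta_0$, then $\zeta'<0$.

Hence $\zeta\le\zeta_0$ until the stop. If $C_2$ is large, then by time $t_1$ the particle has either stopped or entered the set
\[
\{|\xi|<\xi_0,\ |\zeta|\le\zeta_0\}.
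\]
It cannot leave this set without stopping. Up to time $t_1$ it has $r\le4t_1$, so (c) does not occur before then.

Suppose it has not stopped by $t_1$. At that time $Q=\psi+O(1)=O(P)$, so $\log\sigma=-L^3+O(P)$. Afterwards $(\log\sigma)'\asymp t^2$. So the stop occurs at a time $t\le CL$, and in case (c) at a time $t\asymp L$. These constants are numerical. We fix $N$ so that $r<NL-1$ at the stop.

\step{Step 3: the other particles.} We must check that the stop occurs below the level $\rho^*$. Assume, for a continuity argument, that $\cN\le L^{-2}$ for all particles of the sheet. For $t\ge t_1$ we have $r'\asymp1$ along the reference particle, and $\cA,\cB=O(L^2)$ near it. So all particles reach each level of $R$ with $q_s,q_t$ within a factor $2$ of those of the reference particle. The strength of the sheet and its mirror image, up to the current level, is therefore at most
\[
\eta(t)=e^{-L^3/2}+C\sigma(t)\mathbf 1_{t\ge t_1}.
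\]
Integrating \eqref{eq: mixed} between two world lines at fixed $t$ gives
\[
|\Delta Q'|\le C_KL^2|\Delta s|+C\eta+Ce^{-P}.
\]
We also have $s'=e^{2Q-2\psi}/(1+\e)$, where $2\psi_s\ge-3$, and $s'\le e^{\zeta_0}$ for the reference particle. Thus
\[
|\Delta s|'\le C\big(|\Delta Q|+|\Delta s|+e^{-P}\big).
\]
Altogether,
\[
\cN'\le C_KL\,\cN+C\eta+CLe^{-P}.
\]
The Gronwall factor is at most $e^{C_KL^2}\le e^{P/10}$. For $t\ge t_1$, $\sigma$ grows at an exponential rate at least $ct_1^2\gg C_KL$. Hence $\cN\le CL^{-4}$, which improves the assumption. The strength stays below $CL^{-4}$, so the reference particle stops strictly below the level $\rho^*$.

\step{Step 4: the choice of $x_{n+1}$.} Let $\Xi$ be the value of $\min(\xi,\xi_0)$ at the stop. By \eqref{eq: strip} and \eqref{eq: ode}, immediately after the stop we have $\xi<-\xi_0$ in case (a), $\xi>\xi_0$ and $\zeta>0$ in case (b), and $\sigma>L^{-4}$ in case (c). By Cauchy stability, the stopping time and $\Xi$ depend continuously on $x_{n+1}$.

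If the sheet enters with $|s-\ell|\le1$, then \eqref{eq: var} shows that $\zeta\le-P$ until $\xi=-\xi_0$. So $\Xi=-\xi_0$. If it enters with $|s-2t_1|\le1$, it cannot reach $\xi\le\xi_0$ by time $t_1$. It is then stopped by (b), and $\Xi=\xi_0$. We can therefore choose $x_{n+1}$ so that
\[
\Xi=6N_2L_{n+1}/L^2\in(0,1).
\]
The stop is then of type (c). Let $\rho$ be the value of $R$ there, and put $\rho_{n+1}=\rho\rho_n$.

\step{Step 5: readiness.} Near the center, the null coordinate used in (R1) for sheet $n+1$ equals $(\frac14+o(1))L^2\xi$ on $\{R=\rho\}$. Let $U_c$ be its value at the reference particle. By Step 3, the other particles cross within $O(L^{-3})$ of $U_c$. The invariant quantities $\mu q_U/R_U$ and $\mu q_V/R_V$ are $\asymp\sigma=L^{-4}$. This is (R1).

The segment $S_{n+1}$ lies in $\cQ_\rho\cap\{|\xi|\le1\}$, and $m\asymp L$ on it. So (R2) follows from \eqref{eq: Fbound}. All constants here are numerical, and this fixes $C_0$.

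The past of $S_{n+1}$ lies in the union of $J^-(S_n)$, $\cT$, the mirror image of $\cT$, and $\cQ_\rho$. By Propositions \ref{prop: wave} and \ref{prop: collision} and by \eqref{eq: var}, on this union the bounds in (R3) increase by at most $O(L)$ and $O(L^3)$ respectively. This gives (R3) for $n+1$, if $C_1$ and then $K_*$ are large.

Now add later sheets in $|x|>b_{n+1}$. Since $b_{n+1}>b_n$, sheet $n$ is still ready. The history of sheet $n+1$ up to the level $\rho$ lies in $\{U,V\le b_{n+1}\}$, in the original coordinates, and so it is unchanged. Hence (R1), and the strength of that sheet in $\cQ_\rho$, are unchanged too. As long as the hypothesis of Lemma \ref{lem: fast} holds for the added sheets, their strength is far below $L^{-3}$, and Proposition \ref{prop: collision} applies. It yields the bounds of (R3), which improve that hypothesis because $C_1L^3<P_{n+1}/200$. By continuity, (R2) and (R3) persist. So sheet $n+1$ is stably ready.

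Finally, in the original normalization of $R$ we have $\beta=r/2\ge0$ on the center. The element of proper time there is $e^{\psi+r/2}dt\ge e^\psi dt$. By \eqref{eq: Abound}, $\psi\ge cL^3-O(\ell^3)\ge0$ on the last unit interval of $t$ before $S_{n+1}$. This gives the bound on the length.
\qed

\medskip

\noindent\emph{Proof of Theorem \ref{thm: horizon}.}
Choose $x_2,x_3,\dots$ successively by Proposition \ref{prop: capture}, and let $f$ be the sum of all the sheets and their mirror images. A derivative of $f_{n+1}$ of order at most $k$, multiplied by $(1+|p|)^k$, is bounded by a constant depending on $k$ times
\[
\exp\big(-L_n^3+3kP_n\big)=\exp\big(-(1-3k/K_n)L_n^3\big).
\]
Since $K_n\to\infty$, these bounds are summable for every $k$. So the data are admissible.

Let $o_n$ be the midpoint of $S_n$. Sheets later than $n$ do not affect the solution on $J^-(o_n)$. The interiors of these sets increase with $n$, and their union is a future development of the limit data on an open subset of $(-1,1)\times T^2$. By local uniqueness it can be joined to a local development of the whole initial surface. It is therefore part of the maximal development.

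The curve $U=V$, $y=z=0$ is a component of the fixed point set of the reflections and the mirror map, so it is a timelike geodesic. It passes through every $o_n$, and has infinite length by Proposition \ref{prop: capture}.
\qed

\section{The case of arbitrary spatial topology}\label{sec: top}

\noindent\emph{Proof of Theorem \ref{thm: main}.}
Restrict the data $(h,k,f)$ just constructed to $[-2,2]\times T^2$. They are vacuum for $|x|\ge1$, and all the tori $x=\text{const}$ have the same area. In the natural orthonormal frame $e_1,e_2,e_3$, the second fundamental form is $k=\mathrm{diag}(k_1,k_2,k_2)$ with $k_2=e^{\beta-\omega}>0$. The mean curvature $e^{\beta-\omega}(\omega_U+\omega_V+1)$ is positive.

For any functions $k_1(x),k_2(x)$, the constraints assign to $(h,k)$ the energy density and momentum density
\[
\varrho=\tfrac12\mathrm{Scal}_h+2k_1k_2+k_2^2,\qquad j\,e_1,\quad |j|=2|e_1(k_2)| .
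\]
Embed $[-2,2]\times T^2$ in a ball of the given manifold $\Sigma$, and extend $h$ to a metric on $\Sigma$. Choose a constant $\kappa>0$ with $\frac12\mathrm{Scal}_h+3\kappa^2>0$ on $\Sigma$. As $|x|$ runs from $1$ to $2$, change $k$ in three steps.
\begin{enumerate}
\item Keeping $k_2$ fixed, increase $k_1$ to a large constant. Then $j=0$ and $\varrho\ge0$.
\item Move $k_2$ to $\kappa$ through positive values. If the constant in the first step is large enough, then $\varrho>0$ and $|j|\le\varrho/2$.
\item Decrease $k_1$ to $\kappa$. Then $j=0$ and $\varrho>0$.
\end{enumerate}
On the rest of $\Sigma$ put $k=\kappa h$. The mean curvature is positive everywhere.

It remains to define $f$ outside $(-1,1)\times T^2$. Fix non-negative bump functions $\chi_0,\chi_+,\chi_-$ of the orthonormal components of the momentum, each with energy density $1$. Take $\chi_0$ isotropic, and let $\chi_\pm$ have momentum density $\pm\frac34e_1$. In the region of the second step use
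\[
f=\big(\tfrac12\varrho+\tfrac23j\big)\chi_++\big(\tfrac12\varrho-\tfrac23j\big)\chi_-\ge0 .
\]
Elsewhere use $f=\varrho\chi_0$, and interpolate by a partition of unity where $j=0$. This gives admissible data on $\Sigma$ which agree with those of Theorem \ref{thm: horizon} on $[-1,1]\times T^2$. As in the proof of that theorem, their maximal development contains a future complete timelike geodesic.

Suppose the development had a smooth spacelike Cauchy surface $S$ with $H\le0$. Let $\nu$ be its future unit normal. Vlasov matter has $\ric(\nu,\nu)\ge0$, with strict inequality where particles are present, and every particle crosses $S$. So the operator $-\Delta+|k|^2+\ric(\nu,\nu)$ on $S$ has positive principal eigenvalue. As in the proof of \cite[Theorem 3]{GL}, we vary $S$ by the principal eigenfunction, here toward the future, and obtain a Cauchy surface with $H<0$. Hawking's singularity theorem \cite{HE} then bounds the lengths of all timelike curves to its future, a contradiction.
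\qed

\section{Further comments on Conjecture \ref{conj}}\label{sec: comments}

If $\gamma$ is the geodesic of Theorem \ref{thm: horizon}, then $I^-(\gamma)\ne M$. So the future causal boundary has more than one element, as in the example of \cite{GL}. Unlike that example, our spacetimes are not claimed to be future timelike geodesically complete. Singularities may form outside $I^-(\gamma)$, but none of them reaches $\gamma$.

The data are specially chosen, and the distribution function is rapidly decreasing but not compactly supported in momentum. Theorem \ref{thm: main} does not decide whether recollapse holds for generic data, or for compactly supported distributions of massive particles.

The vacuum case also remains open. The gain of proper time in Proposition \ref{prop: collision} is a vacuum effect, and the particles serve only to emit the waves. As their rest mass plays no role, one may ask whether the sheets can be replaced by high frequency gravitational waves travelling along the tori.

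\end{document}
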